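# A non-peaking distance for reflected trajectories and well-posedness of the Vlasov–Poisson system in convex and non-convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the three-dimensional Vlasov–Poisson system with specularly reflecting walls, uniqueness has been known only in convex domains, and only for smooth data that are flat near the grazing set. We remove both restrictions when the normal electric field at the wall is prescribed, under the condition that grazing particles have non-zero acceleration relative to the wall. Particles are treated as trajectories of a hybrid system. They are compared by a distance that identifies each wall state with its reflection, and by a Lyapunov function whose growth rate does not depend on the number of impacts. In a convex container with an outward field, every bounded datum with bounded velocities then has a unique global solution of bounded density, which extends Loeper's theorem to reflecting walls. For Hölder continuous data, global well-posedness persists when the container holds finitely many repelling convex obstacles. In both cases the solution depends Hölder continuously on its datum in the Wasserstein distance.

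## 1 Introduction

The Vlasov–Poisson system describes a collisionless plasma that moves in its own electric field. In the whole three-dimensional space, solutions exist globally [18, 21, 22] and are unique as long as the spatial density is bounded [19]. A laboratory plasma, however, is confined by walls and often surrounds probes or electrodes. When particles are reflected specularly at these surfaces, weak solutions still exist [6], but it is largely unknown whether the initial state determines them.

*Background:* The difficulty comes from the grazing set, where the velocity is tangent to the wall. Guo showed that singularities can form there even on a half-line [9]. He obtained unique classical solutions in a half-space for data that are constant near the grazing set [8]. Hwang and Velázquez [13] proved global well-posedness in bounded convex domains with a prescribed outward field, for $C^{1,\mu}$ data that are constant near the grazing set or vanish there to high order. Conducting walls and less regular boundaries were treated in [12, 4], again for convex domains and flat data. Wu [23] recently propagated velocity moments in general domains, but his uniqueness statement for bounded domains remains in the class of [4]. We know of no uniqueness theorem for a curved reflecting wall that allows general bounded data, or that allows a non-convex domain.

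These results rest on differentiating the particle flow. Derivative bounds near the grazing set are available without a field [10] and for a given smooth field [2]. For the self-consistent Lipschitz fields of [3], they involve a weight that is exponentially singular at that set. The field of a bounded density is not even Lipschitz. Behind an obstacle the flow is not differentiable at all, although Kim and Lee [14] obtained Hölder regularity there for the force-free Boltzmann equation.

Dobrushin [5] and Loeper [19] avoid derivatives by following the distance between pairs of trajectories. With reflections this fails for the Euclidean distance: two nearby particles hit the wall at different times, and in between their velocities are far apart. In control theory this effect is called peaking. Biemond, Heemels, Sanfelice and van de Wouw [1] overcome it with a distance that vanishes on pairs of states related by a jump. They combine it with a Lyapunov function that is the minimum of three branches, according to whether neither, the first or the second trajectory is a jump ahead. A related gluing construction is given in [15]. We apply the idea of [1] to the particles of a plasma.

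*Contributions:* Call a wall attracting if grazing particles are accelerated into it, and repelling if they are accelerated away from it. Our first contribution is a Lyapunov function for pairs of particles at attracting walls. It tolerates log-Lipschitz fields, and its growth rate is uniform up to the grazing set, where the impact frequency is unbounded (Theorem 4). Our second contribution is a bound on the duration of the peak at a repelling wall. This bound is singular, but it is integrable in the velocity at every fixed position (Lemmas 5 and 6).

These estimates yield the main results, Theorems 9 and 10. In any smooth bounded domain whose walls are each attracting or repelling, solutions of bounded density are unique and stable. The data need only be bounded if all walls attract, and Hölder continuous and specular otherwise. In dimensions two and three, the solutions are global in a convex container with repelling convex obstacles. No flatness, smallness or symmetry of the data is assumed.

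*Outline:* Section 2 describes the model and Section 3 constructs the distance. Section 4 introduces the particle trajectories, which are compared at attracting walls in Section 5 and at repelling walls in Section 6. Well-posedness is proved in Section 7. Sections 8 and 9 contain examples and conclusions, and the appendix collects the more standard proofs.

*Notation:* The domain $\Omega\subset\mathbb R^n$, $n\ge2$, is bounded, connected and of class $C^\infty$. The components of $\partial\Omega$ are called walls. Fix a small $r_0>0$ and a function $r\in C^\infty(\bar\Omega)$ that equals $\operatorname{dist}(x,\partial\Omega)$ where this distance is below $r_0$, and is at least $r_0$ elsewhere. Put $N=\nabla r$ and $S=\nabla^2r$. Near the walls, $N$ is the inward unit normal and $SN=0$.

For $z=(x,v)$ with $x\in\partial\Omega$, the reflection is $Gz=(x,v-2(v\cdot N)N)$. A function $\psi$ is *specular* if $\psi(Gz)=\psi(z)$ for all such $z$. The Wasserstein distance with cost $|z_1-z_2|$ is denoted by $W_1$. Finally, $\omega(\xi)=\xi\log(e+1/\xi)$.

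## 2 Plasma model

We study the system

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad f(t,Gz)=f(t,z)\ \text{ for }x\in\partial\Omega,\tag{1a}$$

$$E=\nabla\phi,\qquad \Delta\phi=\sigma(\rho-\rho_b),\qquad E\cdot N=-h\ \text{ on }\partial\Omega,\tag{1b}$$

where $\rho=\int f\,dv$ and $\sigma=\pm1$. The background $\rho_b$ and the outward wall field $h$ are given, smooth and independent of time. Solvability of (1b) fixes the mass at $M=\int_\Omega\rho_b+\sigma\int_{\partial\Omega}h$, which we assume to be positive. The setting of [13] is $\sigma=1$, $\rho_b=0$, $h>0$ and $\Omega$ convex.

**Definition 1.** A function has *speed at most $Q$* if it vanishes for $|v|>Q$. A *datum* is a bounded function $f_0\ge0$ of mass $M$ and finite speed. It is *regular* if it is specular and Hölder continuous on $\bar\Omega\times\mathbb R^n$. A *solution* on $[0,T]$ is a bounded $f\ge0$, weakly-$*$ continuous in time and with bounded $\rho$, such that (1b) holds and

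$$\int f(t)\psi(t)\,dz-\int f_0\psi(0)\,dz=\int_0^t\!\!\int f\,(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)\psi\,dz\,ds\tag{2}$$

for all $t$ and all specular $\psi\in C^1_c([0,T]\times\bar\Omega\times\mathbb R^n)$.

The field of a solution is bounded. If $f_0$ has speed at most $Q_0$, then $f(t)$ has speed at most $Q_0+t\|E\|_\infty$. To see this, test (2) with nonincreasing functions of $|v|-t\|E\|_\infty$ and use that the mass equals $M$.

A particle at $x\in\partial\Omega$ with tangential velocity $w$ is accelerated towards the wall at the rate

$$a(x,w)=h(x)-w\cdot S(x)w.\tag{3}$$

**Assumption 1** (with speed $Q$). We have $a(x,w)\neq0$ for all $x\in\partial\Omega$ and all tangential $w$ with $|w|\le Q$.

Under this assumption $a$ has one sign on each wall. The wall is *attracting* if $a>0$ and *repelling* if $a<0$. By compactness, the assumption persists when $Q$ is increased slightly.

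**Definition 2.** A field $E$ is *admissible* with constant $B$ if $E\cdot N=-h$ on $\partial\Omega$, $|E|\le B$, and
$$|E(t,x)-E(t',x')|\le B\,\omega(|t-t'|+|x-x'|).$$

Since $\omega$ is increasing,

$$\omega(\xi)\le2L(\xi+\varepsilon)\qquad\text{for }0<\varepsilon\le 1/e,\quad L:=\log(1/\varepsilon).\tag{4}$$

**Lemma 1.** *Let $0\le f\le\Lambda$ have mass $M$ and speed at most $Q$, and let it satisfy (2) for some bounded field. Let $E$ be obtained from its density by (1b).*

1. *$E$ is admissible and bounded in $H^1(\Omega)$, with constants that depend on $f$ only through $\Lambda$ and $Q$.*
2. *If $\rho(t)$ is bounded in a Hölder space, then $E(t,\cdot)$ is uniformly Lipschitz.*
3. *For two such functions and any coupling $\pi$ of $\rho_1(t)$ and $\rho_2(t)$,*
$$\|E_1(t)-E_2(t)\|_{L^{3/2}(\Omega)}\le C\|x_1-x_2\|_{L^{3/2}(\pi)}.$$

*Proof.* See the appendix. ∎

The particles obey the hybrid system

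$$\dot x=v,\quad\dot v=E(t,x)\quad\text{in }\bar\Omega,\qquad\qquad z^+=Gz\quad\text{if }x\in\partial\Omega,\ v\cdot N<0.\tag{5}$$

Its jumps are called *impacts*. Trajectories are taken right-continuous, and an impact at the initial time is allowed.

The bouncing ball $\ddot r=-1$ shows what a comparison of trajectories has to handle. Two balls that leave the floor with close speeds $\theta_1,\theta_2$ produce a peak in the velocity difference at every impact. In addition, their phases drift apart at the rate $|\theta_1^{-1}-\theta_2^{-1}|$, which is not $O(|\theta_1-\theta_2|)$ uniformly near grazing. The distance in Section 3 removes the peaks, and a weight in Section 5 compensates for the drift.

## 3 Distance function design

Let $\chi=\chi(r)\in[0,1]$ be a smooth cut-off that equals one near $r=0$. Choose its support in $[0,r_0)$ and so small that $\|\chi rS\|\le1/2$. Define

$$u=v\cdot N,\qquad w=v-\chi uN,\qquad y=x-\chi rN,\qquad p=(I+\chi rS)w,\qquad q=(y,p).\tag{6}$$

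The state is a Lipschitz function of $(q,r,u)$ on sets of bounded speed, because

$$x=y+\chi(r)\,r\,N(y),\qquad v=(I+\chi rS)^{-1}p+\chi uN.\tag{7}$$

**Definition 3.** Let $\iota(z)=(q,r,ru,u^2)$. The distance function is $d(z_1,z_2)=|\iota(z_1)-\iota(z_2)|$.

**Lemma 2.** *On any set of states with bounded speed:*

1. *$\iota$ is specular, and $d(z_1,z_2)=0$ exactly when $z_2=z_1$ or $z_2=Gz_1$;*
2. *$|x_1-x_2|\le Cd$ and $r(x_1)|z_1-z_2|\le Cd$;*
3. *$|\psi(z_1)-\psi(z_2)|\le C\|\psi\|_{C^\gamma}d^{\gamma/2}$ for every specular $\psi\in C^\gamma$.*

*Proof.* Items 1 and 2 follow from (7) and the identity $r_1(u_1-u_2)=(r_1u_1-r_2u_2)-u_2(r_1-r_2)$. For item 3 we may assume that $d$ is small. If $r_1\ge\sqrt d$, use item 2. Otherwise let $\bar x$ be the boundary point nearest to $x_1$, and put $\bar z=(\bar x,v_1)$. Then $|z_1-\bar z|\le\sqrt d$. Since $\big||u_1|-|u_2|\big|\le\sqrt d$, the state $z_2$ lies within $C\sqrt d$ of $\bar z$ or of $G\bar z$. ∎

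The term $\chi rSw$ in (6) is chosen so that, between impacts,

$$\dot q=\Phi(x,p,ru)+\Psi(x)E,\qquad\dot r=u,\qquad\dot u=F:=v\cdot Sv+N\cdot E=\Phi_0(x,p,ru)+N\cdot E,\tag{8}$$

with $\Phi,\Phi_0,\Psi$ smooth up to the boundary. Away from the walls this is clear, since $u=(ru)/r$. Near the walls, $F=w\cdot Sw+N\cdot E$ and $\dot w=E-FN-uSw$, so that

$$\dot y=w-rSw,\qquad\dot p=E-FN+r\tfrac{d}{dt}(Sw).$$

As $\frac d{dt}(Sw)$ is affine in $u$, the variable $u$ enters only through $ru$. Thus $\dot q$ and $F$ do not jump at impacts. Moreover, $\iota$ is Lipschitz in time along trajectories of bounded speed.

## 4 Particle trajectories

Let Assumption 1 hold with speed $Q$, and choose $\delta>0$ such that it holds with $\bar Q=Q+3\delta$. In Sections 4–6, all fields are admissible with constant $B$ and all speeds are at most $\bar Q$. The positive constants $c,C$ may depend on $\Omega,h,\bar Q,\delta,B$. They do not depend on $\varepsilon$ or on the trajectories.

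Choose $r_*>0$ so small that $\chi=1$ on $[0,r_*]$ and $F\ge c$ in the set $\Omega_-$ of points within distance $r_*$ of a repelling wall. Extend $a$ from the attracting walls to a smooth function $\bar a(q)\ge c$, taking $\bar a=1$ if there are none. On those walls $F=-\bar a(q)$. Comparison with the nearest boundary point therefore gives

$$|F+\bar a(q)|\le C\omega(r)\qquad\text{at distance at least }r_*/4\text{ from the repelling walls}.\tag{9}$$

We work on an interval $[0,\tau]$ with $\tau\le1$, $B\tau\le\delta$ and $\bar Q\tau\le r_*/8$. The value of $\tau$ will be reduced finitely many times, which does not increase the constants. Two trajectories that start within distance $r_*/8$ of each other fall under at least one of the following cases:

- **(A)** both stay at distance at least $r_*/4$ from the repelling walls;
- **(R)** both stay in $\Omega_-$.

Let $\Gamma$ be the set of states on attracting walls with $u=0$. From now on, trajectories are understood to avoid $\Gamma$.

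**Lemma 3.** *For $s\in[0,\tau]$ and $z\notin\Gamma$ with $|v|\le Q+2\delta$, there is a unique trajectory $Z(\cdot\,;s,z)$ of (5) on $[0,\tau]$ that passes through $z$ at time $s$ and has finitely many impacts.*

*Proof.* Between impacts, Osgood's theorem applies. In case (R), $u$ increases strictly and can only jump upwards. Hence there is at most one impact, and a tangential contact is passed without a jump.

In case (A), the function $\alpha=u^2/2+\bar a(q)r$ is continuous across impacts, and (9) gives $|\dot\alpha|\le C\omega(\alpha)$. Thus $\alpha$ has a positive lower bound along the trajectory, as in the velocity lemma of [8]. The normal speeds at the wall are then bounded below. Since $F$ is bounded, so are the times between impacts. ∎

In the next two sections, $z_1(t)$ and $z_2(t)$ are trajectories for two fields $E_1$ and $E_2$. We write $m$ for the Euclidean distance between their initial states, and

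$$d(t)=d(z_1(t),z_2(t)),\qquad e_j(t)=|E_1-E_2|(t,x_j(t)).$$

## 5 Lyapunov function design for attracting walls

Assume case (A). We first rescale the normal motion to that of a ball under unit gravity. By (8), the function $A(t)=\bar a(q_1(t))$ is $C^1$, and $\dot A$ is bounded and has modulus of continuity $C\omega$. Extend $A$ affinely and mollify it at scale $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is a small constant. The result satisfies

$$A_\varepsilon\ge c,\qquad|A-A_\varepsilon|\le C\varepsilon,\qquad|\dot A_\varepsilon|\le C,\qquad|\ddot A_\varepsilon|\le CL.$$

Put $b=A_\varepsilon^{-1/3}$. Then $b$, $1/b$ and $\dot b$ are bounded, and $|\ddot b|\le CL$. Using this same $b$ for both trajectories, define

$$R_i=\frac{r_i}{b},\qquad U_i=bu_i-\dot b\,r_i,\qquad\theta_i=\sqrt{U_i^2+2R_i},\qquad\zeta_i=\frac{U_i}{\theta_i}.\tag{10}$$

We have $0<\theta_i\le C$, $|\zeta_i|\le1$ and $R_i=\theta_i^2(1-\zeta_i^2)/2$. At an impact, $\theta_i$ is continuous and $\zeta_i$ jumps from $-1$ to $1$. The jump map has thus become the affine map $\zeta\mapsto\zeta+2$, and we can use a minimum of three branches as in [1]. Define

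$$\Delta=\min\big(|\zeta_1-\zeta_2|,\ |\zeta_1-(\zeta_2+2)|,\ |(\zeta_1+2)-\zeta_2|\big),$$

$$V=|q_1-q_2|+|\theta_1-\theta_2|+\theta_1\theta_2\Delta.\tag{11}$$

**Theorem 4.** *In case (A), $V$ is absolutely continuous on $[0,\tau]$, and*

$$d\le CV,\qquad V(0)\le Cm^{1/2},\qquad\dot V\le CL(V+\varepsilon)+Ce_1\quad\text{a.e.}\tag{12}$$

*Proof.* The quantity $\Delta$ is the distance between $\zeta_1$ and $\zeta_2$ in $\mathbb R/2\mathbb Z$. Hence $V$ is unchanged by impacts, and it is absolutely continuous.

Put $\eta=|\theta_1-\theta_2|$. We shall use the inequalities

$$|\zeta_1^2-\zeta_2^2|\le2\Delta,\qquad(1-\zeta_1^2)|\zeta_1-\zeta_2|\le4\Delta,\qquad\theta_1^2\Delta\le CV.\tag{13}$$

The first holds because $|\zeta|$ is the distance to $0$ in $\mathbb R/2\mathbb Z$. The second is trivial on the first branch, and on the other branches $\Delta=2-|\zeta_1-\zeta_2|\ge1-|\zeta_1|$. The third follows from $\Delta\le1$ and $\theta_1^2\le\theta_1\theta_2+\theta_1\eta$.

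By (13), the quantities $R=\theta^2(1-\zeta^2)/2$, $RU=\theta^3\zeta(1-\zeta^2)/2$ and $U^2=\theta^2\zeta^2$ differ by at most $CV$ between the two trajectories. Since

$$r=bR,\qquad ru=RU+b\dot bR^2,\qquad u^2=b^{-2}U^2+2b^{-1}\dot b\,RU+\dot b^2R^2,$$

we obtain $d\le CV$.

At the initial states, $|\theta_1^2-\theta_2^2|+|U_1-U_2|\le Cm$. Together with $\eta^2\le|\theta_1^2-\theta_2^2|$ and $\theta_1\theta_2\Delta\le|\theta_2U_1-\theta_1U_2|$, this gives the bound on $V(0)$.

It remains to estimate $\dot V$. Let a prime denote $b^2\,d/dt$. From (8) and (10),

$$R_i'=U_i,\qquad U_i'=-1+g_i,\qquad g_i:=b^3(F_i+A_\varepsilon)-b^2\ddot b\,r_i,$$

and consequently

$$\theta_i'=\zeta_ig_i,\qquad\zeta_i'=\frac{-1+(1-\zeta_i^2)g_i}{\theta_i}.\tag{14}$$

Abbreviate $H=L(V+\varepsilon)+e_1$. By (4), (8), (9) and $d\le CV$,

$$|g_1|\le CL\big(\theta_1^2(1-\zeta_1^2)+\varepsilon\big),\qquad|g_1-g_2|+|\dot q_1-\dot q_2|\le CH.\tag{15}$$

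For the amplitudes, (13)–(15) give

$$|\eta'|\le|g_1||\zeta_1-\zeta_2|+|g_1-g_2|\le CL(\theta_1^2\Delta+\varepsilon)+CH\le CH.$$

For the phases, we use $|\Delta'|\le|\zeta_1'-\zeta_2'|$ and the identity

$$\theta_1\theta_2(\zeta_1'-\zeta_2')=\theta_1-\theta_2+\theta_2(1-\zeta_1^2)g_1-\theta_1(1-\zeta_2^2)g_2.$$

It follows that

$$|(\theta_1\theta_2\Delta)'|\le\eta+C|g_1|(\Delta+\eta)+C|g_1-g_2|\le CH.$$

Adding the three contributions proves (12). ∎

**Remark 1.** During a peak, $|\zeta_1-\zeta_2|$ is of order one, but it is multiplied by $g_1$, which is small at the wall. The weight $\theta_1\theta_2$ turns the singular phase drift into $\eta$. For these two reasons the number of impacts does not appear in (12).

**Remark 2.** The rescaling by $b$ is the classical Ermakov transformation, cf. [17]. Energy and phase coordinates for a single grazing trajectory were used in [13], where a rescaling of the phase is also sketched for smooth fields. The new ingredient is the pairwise function (11), together with an estimate that holds for log-Lipschitz fields.

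## 6 Stability of trajectories in the presence of repelling walls

In case (R) there is at most one peak. Since $d$ is Lipschitz in time, it suffices to bound its duration.

**Lemma 5.** *In case (R), let $t_1$ be the first time at which one of the two trajectories has an impact, and let $\vartheta>0$ be the normal speed of that impact. Put*

$$\mu=|z_1-z_2|(t_1^-),\qquad\xi=|x_1-x_2|(t_1),\qquad\kappa=\mu+\min(\sqrt\xi,\ \xi/\vartheta).$$

*There is $t_2\in[t_1,\tau]$ such that no impact occurs after $t_2$ and $d\le C\kappa$ on $[t_1,t_2]$. If $t_2<\tau$, then also $|z_1-z_2|(t_2)\le C\kappa$.*

*Proof.* By symmetry, let the impact belong to $z_1$. Let $t_2$ be the first time in $[t_1,\tau]$ with $u_2\ge0$, or $t_2=\tau$ if there is none. After $t_2$ both normal velocities are positive, so there are no further impacts.

Suppose that $\ell=t_2-t_1>0$, and put $\bar u=-u_2(t_1)$. Then $|\bar u-\vartheta|\le C\mu$. On $(t_1,t_2)$ we have $u_2<0$ and $c\le\dot u_2\le C$. Hence $\ell\le C\bar u$, and $-u_2\ge\bar u/2$ on a fixed fraction of this interval. Therefore

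$$\bar u\,\ell\le Cr_2(t_1)\le C\xi.$$

This gives $\ell\le C\sqrt\xi$. If $\bar u\ge\vartheta/2$, it also gives $\ell\le C\xi/\vartheta$. If $\bar u<\vartheta/2$, then $\bar u\le C\mu$, and so $\ell\le C\mu$. In all cases $\ell\le C\kappa$.

Both $\iota$ and $(x,w,|u|)$ are Lipschitz in time, so their differences are at most $C(\mu+\ell)$ on $[t_1,t_2]$. If $t_2<\tau$, then $u_1,u_2\ge0$ at $t_2$, and the difference of $(x,w,|u|)$ controls that of $z$. ∎

The factor $1/\vartheta$ is unbounded, but we can average it over velocities. A velocity average of the grazing singularity also underlies the force-free analysis in [14]. For a given field and $x\in\Omega$, define

$$k(s,z)=1+\frac{t_*-s}{\vartheta}$$

if the trajectory through $z$ at time $s$ has an impact on a repelling wall at a time $t_*\in(s,\tau)$, with normal speed $\vartheta$. Otherwise put $k=1$. Impacts are transversal, so the first alternative holds on an open set on which $k$ is continuous.

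**Lemma 6.** *Let $E$ also be Lipschitz in $x$. With $\tau$ and $C$ depending on its Lipschitz constant,*

$$\sup_{s,x}\int_{|v|\le Q}k(s,x,v)^{3/2}\,dv\le C.$$

*Proof.* Only points $x$ within distance $r_*/8$ of a repelling wall matter, and all trajectories from such a point stay in $\Omega_-$. Fix $s$, $x$ and the tangential velocity $w$. Let $J$ be the set of numbers $\nu$ such that $v=w+\nu N(x)$ satisfies $|v|\le Q$ and $k>1$.

Take $\nu_1<\nu_2$ in $J$, with trajectories $z_1,z_2$, and put $\beta=\nu_2-\nu_1$. Until the first impact of either trajectory, the Lipschitz bound gives

$$|x_2-x_1|\le C\beta(t-s),\qquad|v_2-v_1-\beta N(x)|\le C\beta(t-s)^2.$$

For small $\tau$ it follows that $u_2-u_1\ge\beta/2$, and hence $r_2-r_1\ge\beta(t-s)/2$. So $z_1$ has its impact first, say at time $t_*$ with normal speed $\vartheta$. At that time,

$$r_2\ge\beta(t_*-s)/2,\qquad u_2\ge-\vartheta.$$

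Because $\dot u_2\ge c$, the height $r_2$ can decrease by at most $\vartheta^2/(2c)$ afterwards. As $z_2$ does reach the wall, $c\beta(t_*-s)\le\vartheta^2$. Letting $\nu_2$ tend to $\sup J$, we find

$$k(s,x,w+\nu_1N)\le1+C(\sup J-\nu_1)^{-1/2}.$$

The power $3/2$ of this bound is integrable in $\nu_1$. Integration over $w$ completes the proof. ∎

We now combine the two types of wall. Let $k_j$ be the weight associated with $E_j$.

**Theorem 7.** *For sufficiently small $\tau$, any two trajectories satisfy*

$$d(t)\le C\big(m+\|E_1-E_2\|_\infty\big)^{1/8}\qquad\text{on }[0,\tau].\tag{16}$$

*Suppose in addition that there are no repelling walls, or that both fields are Lipschitz in $x$. In the latter case, let $\tau$ and $C$ depend on the Lipschitz constants. Then, for all $\varepsilon\le\varepsilon_0$,*

$$d(t)\le C\varepsilon^{-Ct}(m^{1/2}+\varepsilon)+C\sum_{j=1}^2\int_0^t\varepsilon^{-C(t-s)}k_j(s,z_j(s))\,e_j(s)\,ds.\tag{17}$$

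*Proof.* Since $d$ is bounded, we may assume $m<r_*/8$. For (16) we may also assume that $\bar m=m+\|E_1-E_2\|_\infty$ is small.

In case (A), Theorem 4 and Grönwall's lemma give (17) with $k_j$ replaced by $1$, for all admissible fields. Taking $C\tau\le1/2$ and $\varepsilon=\bar m$ gives $d\le C\bar m^{1/4}$.

Consider case (R). On an interval without impacts, $D=|z_1-z_2|$ satisfies $\dot D\le CL(D+\varepsilon)+\|E_1-E_2\|_\infty$. As above, this yields $D\le C(D_0+\|E_1-E_2\|_\infty)^{1/2}$, where $D_0$ is the value at the start of the interval. Apply this bound before $t_1$, Lemma 5 on $[t_1,t_2]$, and this bound again after $t_2$. Each step costs at most one square root, which proves (16).

If the fields are Lipschitz, then before the first impact we have, for either $j$,

$$D(t)\le Cm+C\int_0^te_j\,ds,\qquad|x_1-x_2|(t)\le Cm+C\int_0^t(t-s)e_j\,ds.$$

Let $z_j$ be the trajectory with the first impact, at $t_1<\tau$. The quantity $\kappa$ in Lemma 5 then obeys

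$$\kappa\le Cm^{1/2}+C\int_0^{t_1}\Big(1+\frac{t_1-s}{\vartheta}\Big)e_j\,ds,$$

and the bracket equals $k_j(s,z_j(s))$. Lemma 5, followed by Grönwall's lemma after $t_2$, gives (17) for $t<\tau$. The case $t=\tau$ follows by continuity. ∎

The theorem applies from any initial time. It also applies backwards in time, because (5) is reversible and $d$ is invariant under $v\mapsto-v$.

## 7 Well-posedness of the Vlasov–Poisson system

To use Theorem 7 we need to know that weak solutions follow the trajectories.

**Lemma 8.** *Let Assumption 1 hold with speed $Q$, let $E$ be admissible, and let $f_0$ be a datum with speed at most $Q$. For $\tau$ small, define $f(t,z)=f_0(Z(0;t,z))$ for $|v|\le Q+2\delta$, and $f=0$ elsewhere. Then $f(t)$ is the image of $f_0$ under $Z(t;0,\cdot)$, and $f$ satisfies (2). If $E\in L^\infty(0,\tau;H^1)$, it is the only bounded function of finite speed that satisfies (2).*

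*Proof.* See the appendix. ∎

**Theorem 9** (uniqueness and stability). *Let $n\ge2$ and let Assumption 1 hold with speed $Q$. Let $f_1,f_2$ be solutions of (1) on $[0,T]$ with speed at most $Q$. Suppose that one of the following holds:*

1. *all walls are attracting;*
2. *the data $f_1(0)$ and $f_2(0)$ are regular.*

*Then there are $C,\gamma>0$ such that*

$$\sup_{t\le T}W_1(f_1(t),f_2(t))\le C\,W_1(f_1(0),f_2(0))^\gamma.\tag{18}$$

*In particular, equal data give equal solutions. The constants depend only on $\Omega,h,\rho_b,Q,T$, on $\|f_j(0)\|_\infty$ and, in case 2, on the Hölder exponents and norms of the data. If a datum is regular, then so is the solution at every time.*

*Proof.* By Lemmas 1 and 8, the fields are admissible and each $f_j$ is transported by its flow $Z_j$. In particular, $\|f_j(t)\|_\infty\le\|f_j(0)\|_\infty$.

Suppose that $f_j(0)$ is regular with exponent $\gamma_0$. Apply (16) backwards in time with equal fields, and use item 3 of Lemma 2. This shows that $f_j(t)$ is bounded in $C^{\gamma_0/16}$ for $t\le\tau$. It is specular because $z$ and $Gz$ lie on the same trajectory. After finitely many steps we obtain a Hölder bound on $[0,T]$, and Lemma 1 shows that $E_j$ is uniformly Lipschitz in $x$. Thus (17) is available in both cases. In case 1 we have $k_j=1$.

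Let $\pi$ be an optimal coupling of the data, let $W=W_1(f_1(0),f_2(0))$, and define

$$\lambda(t)=\big\|d\big(Z_1(t;0,z_1),Z_2(t;0,z_2)\big)\big\|_{L^{3/2}(\pi)}.$$

The image of $\pi$ under the two flows couples $f_1(s)$ and $f_2(s)$. By Lemmas 6, 1 and 2,

$$\|k_je_j(s)\|_{L^{3/2}(\pi)}^{3/2}=\iint f_j\,k_j^{3/2}|E_1-E_2|^{3/2}\,dv\,dx\le C\|E_1(s)-E_2(s)\|_{L^{3/2}}^{3/2}\le C\lambda(s)^{3/2}.$$

Jensen's inequality gives $\|m^{1/2}\|_{L^{3/2}(\pi)}\le CW^{1/2}$. Taking norms in (17), we obtain

$$\lambda(t)\le C\varepsilon^{-Ct}(W^{1/2}+\varepsilon)+C\int_0^t\varepsilon^{-C(t-s)}\lambda(s)\,ds.$$

Apply Grönwall's lemma to $\varepsilon^{Ct}\lambda(t)$. For $C\tau\le1/2$ the result is

$$\lambda(t)\le C\varepsilon^{-1/2}(W^{1/2}+\varepsilon).$$

Choose $\varepsilon=\min(\varepsilon_0,W^{1/2})$, or let $\varepsilon\to0$ if $W=0$. Then $\lambda\le CW^{1/4}$ on $[0,\tau]$.

Finally we return to the Euclidean distance. Since $\rho_1$ is bounded, the layer $\{r<\beta\}$ carries mass at most $C\beta$. Item 2 of Lemma 2 therefore gives $W_1(f_1(t),f_2(t))\le C(\beta+\lambda(t)/\beta)$ for every $\beta>0$. This proves (18) on $[0,\tau]$ with $\gamma=1/8$. Finitely many repetitions cover $[0,T]$. ∎

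**Theorem 10** (well-posedness). *Let $f_0$ be a datum with speed at most $Q_0$.*

1. *If Assumption 1 holds with speed $Q_0$, then (1) has a solution on some interval $[0,T]$, $T>0$.*
2. *Let $n\in\{2,3\}$ and $\Omega=\Omega_0\setminus(K_1\cup\dots\cup K_l)$, $l\ge0$. Here $\Omega_0$ is smooth, bounded and convex, and the $K_i\subset\Omega_0$ are disjoint smooth compact convex bodies. If $h>0$ on $\partial\Omega_0$ and $h<0$ on each $\partial K_i$, then (1) has a solution on $[0,\infty)$.*

*In both cases the solution is unique in the class of Definition 1, provided that all walls are attracting or $f_0$ is regular.*

*Proof.* For item 1, choose $Q>Q_0$ for which Assumption 1 holds. Let $B$ be the constant of Lemma 1 for $\Lambda=\|f_0\|_\infty$ and this $Q$, and reduce $\tau$ so that $B\tau\le Q-Q_0$. The admissible fields with constant $B$ form a convex compact subset of $C([0,\tau]\times\bar\Omega)$. It is non-empty, as it contains the time-independent field of $f_0$.

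To a field in this set, associate the function $f$ of Lemma 8, and then the field given by (1b). This map sends the set into itself by Lemma 1. If a sequence of fields converges uniformly, then by (16) the associated bounded densities converge weakly at each time. By (19) below, their fields converge pointwise, and hence uniformly by compactness. Schauder's theorem gives a fixed point, and thus a solution. Its lifespan depends on $f_0$ only through $Q_0$ and $\|f_0\|_\infty$.

In item 2, $S\le0$ on $\partial\Omega_0$ and $S\ge0$ on each $\partial K_i$. Hence Assumption 1 holds with every speed. Lemma 11 in the appendix bounds the speed a priori on each finite interval, so the local construction can be repeated with steps of fixed length.

For uniqueness, suppose that another solution agrees with the constructed one up to time $t$. By the observation after Definition 1, its speed remains for a short further time in a range where Assumption 1 holds. Theorem 9 extends the agreement beyond $t$, and weak continuity in time completes the argument. ∎

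## 8 Examples

### Convex container

Let $\Omega\subset\mathbb R^3$ be smooth and convex, with $\sigma=1$, $\rho_b=0$ and $h>0$, as in [13]. The only wall is attracting at every speed. Hence every datum has a unique global solution, and (18) holds. For instance, $f_0$ may be a suitable multiple of the indicator function of any bounded set of positive measure. Its discontinuities may cross the grazing set, and it need not satisfy the boundary condition.

### Spherical probe

Let $\Omega=\{1<|x|<2\}\subset\mathbb R^3$, with $h=h_1$ on the inner sphere and $h=h_2>0$ on the outer one. By (3), $a=h_1-|w|^2$ on the inner wall and $a=h_2+|w|^2/2$ on the outer wall.

If $h_1<0$, the probe repels. Every regular datum, radial or not, then has a unique global solution, which stays Hölder continuous although particles graze the probe. If $h_1>0$, Assumption 1 holds for $Q<\sqrt{h_1}$. Bounded solutions are then unique as long as their speed stays below that of a circular orbit along the probe.

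### Domain of arbitrary shape

Let $\Omega$ be any smooth bounded domain whose principal curvatures are at most $\kappa_0$ in absolute value. If $h>\kappa_0Q_0^2$, all walls are attracting at speed $Q_0$. The problem is then locally well-posed for all data with speed at most $Q_0$.

## 9 Conclusion

We compared reflected particles by a distance that identifies the states before and after an impact. This extends the coupling method of Dobrushin and Loeper to the Vlasov–Poisson system with specular walls and a prescribed normal field. At attracting walls, a weighted three-branch Lyapunov function removes the need for flat or differentiable data. At repelling walls, an averaged bound on the duration of the peak gives uniqueness in non-convex domains.

Three cases are not covered. The first is a wall on which $a$ vanishes within the range of speeds of the solution. The second is an attracting conducting wall, where the normal field is unknown and need not have the regularity used in Section 5. The third is uniqueness for merely bounded data in the presence of a repelling wall.

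## Appendix: Proofs

*Proof of Lemma 1.* The classical bounds for the Neumann function of a smooth domain [16] give

$$E(t,x)=E_*(x)+\int_\Omega K(x,x')\rho(t,x')\,dx',\qquad|K|\le\frac C{|x-x'|^{n-1}},\qquad|\nabla_{x,x'}K|\le\frac C{|x-x'|^{n}},\tag{19}$$

with a fixed smooth field $E_*$. Boundedness and the modulus $C\omega$ in $x$ follow by the usual splitting of the integral.

For the modulus in time, cut off $K(x,\cdot)$ smoothly at distance $\beta=|t-t'|$ from $x$. The near part contributes $O(\beta)$. The gradient of the far part has $L^1$ norm $O(\log(e+1/\beta))$. Using the far part as a test function in (2), with the bounded current $j=\int vf\,dv$, shows that it contributes $O(\omega(\beta))$. The $H^1$ bound and item 2 are the standard $H^2$ and Schauder estimates for the Neumann problem.

For item 3, take a vector field $X$ with $\|X\|_{L^3}\le1$. By the Helmholtz decomposition [7], $X=\nabla\psi+X_0$, where $\|\psi\|_{W^{1,3}}\le C$ and $X_0$ annihilates gradients. Extend $\psi$ to $W^{1,3}(\mathbb R^n)$, and let $\mathcal M$ be the maximal function of $|\nabla\psi|$. Then $\|\mathcal M\|_{L^3}\le C$, and outside a null set [11],

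$$|\psi(x_1)-\psi(x_2)|\le C|x_1-x_2|\big(\mathcal M(x_1)+\mathcal M(x_2)\big).$$

By (1b),

$$\int(E_1-E_2)\cdot X\,dx=-\sigma\int\big(\psi(x_1)-\psi(x_2)\big)\,d\pi.$$

The marginals of $\pi$ have bounded densities, so Hölder's inequality gives the claim. ∎

*Proof of Lemma 8.* First let $E$ be smooth. The free flow is divergence-free, and an impact preserves the flux measure, whose density is $|v\cdot N|$. The states whose trajectories touch a repelling wall tangentially form a set of dimension at most $2n-1$. Hence

$$\int_{|v|\le Q+2\delta}\psi(Z(t;s,z))\,dz=\int\psi\,dz\tag{20}$$

for all continuous specular $\psi$ with speed at most $Q+\delta$.

A general admissible field is a uniform limit of smooth fields that are admissible with constant $CB$. To obtain them, extend $E$, mollify it, and correct the normal component by a multiple of $\chi N$ whose coefficient is constant along normals. We take $\tau$ adapted to the constant $CB$. By (16), the flows converge uniformly with respect to $d$, so (20) passes to the limit.

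Thus the flow preserves Lebesgue measure, and $f(t)$ is the image of $f_0$. For a specular test function, $\psi(t,Z(t;0,z))$ is continuous and piecewise $C^1$ in $t$. Integrating its derivative against $f_0$ gives (2).

For uniqueness we use Mischler's trace theorem [20] in the following form. Let $E$ be bounded and in $L^\infty(0,\tau;H^1)$, and let $g$ be a bounded distributional solution of the Vlasov equation with finite speed. Then $g$ is continuous in time with values in $L^1$ and has a bounded trace on the walls. Moreover, Green's formula holds for $g$ and for $g^2$, and the trace of $g^2$ is the square of the trace of $g$.

Apply this to the difference $g$ of two functions that satisfy (2). Comparing Green's formula with (2) shows that the trace of $g$ is specular. The boundary flux of $g^2$ therefore vanishes, and $\int g(t)^2\,dz=0$. ∎

The last lemma adapts the method of Pfaffelmoser and Schaeffer [21, 22]. Speed bounds in the presence of reflecting walls were obtained earlier in [13, 4, 23]. We include a short proof that covers our solutions.

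**Lemma 11.** *In the setting of item 2 of Theorem 10, the speed of any solution on $[0,T']$, $T'\le T$, is bounded in terms of $\Omega,h,\rho_b,T,Q_0$ and $\|f_0\|_\infty$.*

*Proof.* In this proof the constants do not depend on the speed of the solution. By Lemma 8, $f$ is transported by a measure-preserving flow, along which $|v|$ changes at a rate of at most $|E|$. Let $P(t)$ be $2$ plus the largest speed up to time $t$.

If $n=2$, then (19) gives $|E|\le C(1+\|\rho\|_\infty^{1/2})\le CP$, and Grönwall's lemma applies.

Let $n=3$, and write $P=P(T')$. We first bound the kinetic energy $\mathcal K=\frac12\int|v|^2f\,dz$. Testing (2) with $|v|^2/2$ gives $\dot{\mathcal K}=\int j\cdot E\,dx$. Testing with $\phi(t)+\phi(s)$ and using (1b) gives

$$\|E(t)\|_2^2-\|E(s)\|_2^2=-\sigma\int_s^t\!\!\int j(t')\cdot\big(E(t)+E(s)\big)\,dx\,dt'.$$

Since $E$ is continuous, summing over fine partitions shows that $\mathcal K+\frac\sigma2\|E\|_2^2$ is conserved. The standard interpolation bounds

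$$\|\rho\|_{5/3}\le C\mathcal K^{3/5},\qquad\|E\|_2^2\le C(1+\|\rho\|_{6/5}^2)\le C(1+\mathcal K^{1/2})$$

then show that $\mathcal K$ and $\|\rho\|_{5/3}$ are bounded, for either sign $\sigma$. Consequently, for $0\le\tilde\rho\le\rho$,

$$\int\frac{\tilde\rho(x')}{|x-x'|^2}\,dx'\le C\|\tilde\rho\|_{5/3}^{5/9}\|\tilde\rho\|_\infty^{4/9}\le C\|\tilde\rho\|_\infty^{4/9}.\tag{21}$$

In particular, $|E|\le CP^{4/3}$.

The quantity $Y=\dot y=Dy(x)v$ does not jump at impacts, and $|\dot Y|\le CP^2$. By (7), $|Dy(x)v|\ge c|v|$ whenever $v\cdot N=0$. Slicing by planes orthogonal to $N$ gives, for all $x$ and $Y_*$,

$$\big|\{v:\ |v|\le\alpha,\ |Dy(x)v-Y_*|\le\beta\}\big|\le C\alpha\min(\alpha,\beta)^2.\tag{22}$$

Fix a trajectory $x_*(t)$ of the solution, with associated $Y_*(t)$. Let $I$ be an interval of length at most $\ell=cP^{-3/2}$. For small $c$, each speed varies by at most $1$ on $I$, and each difference $Y-Y_*$ varies by at most $\sqrt P/2$. We estimate

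$$\int_I\int\frac{f(t,z)}{|x-x_*(t)|^2}\,dz\,dt\tag{23}$$

by classifying the particles according to their states at the start of $I$.

The particles with $|Y-Y_*|<\sqrt P$ have density at most $CP^2$ throughout $I$, by (22). By (21), they contribute at most $C\ell P^{8/9}$.

Divide the others into $O(\log^2P)$ dyadic classes

$$\alpha\le2+|v|<2\alpha,\qquad\beta\le|Y-Y_*|<2\beta,\qquad\beta\ge\sqrt P.$$

Each class has mass at most $C\alpha^{-2}$ and, throughout $I$, density at most $C\alpha^2\beta$. Its contribution from $|x-x_*|\le\varrho$ is therefore at most $C\ell\alpha^2\beta\varrho$.

For each particle of the class, the component of $y-y_*$ along the initial value of $Y-Y_*$ increases at a rate of at least $\beta/2$. Since $|y-y_*|\le C|x-x_*|$,

$$\int_I\mathbf 1_{\{|x-x_*|>\varrho\}}\,|x-x_*|^{-2}\,dt\le\frac C{\beta\varrho}.$$

The class thus contributes at most $C\ell\alpha^2\beta\varrho+C(\alpha^2\beta\varrho)^{-1}$. The choice $\alpha^2\beta\varrho=\ell^{-1/2}$ makes this $C\ell^{1/2}$.

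Altogether, (23) is at most $C\ell(P^{8/9}+P^{3/4}\log^2P)\le C\ell P^{8/9}$. Summing over at most $1+T/\ell$ intervals and using (19), we obtain

$$P\le2+Q_0+C(1+T)P^{8/9},$$

which bounds $P$. ∎
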